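\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\X}{\mathsf{X}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\TV}[1]{|#1|_{\mathrm{TV}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title{Cutoff for energy exchange chains of mechanical origin}
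\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  A basic question about a model of heat conduction is how long a finite
  system takes to reach equilibrium. We consider the Markov chain proposed
  by Gaspard and Gilbert for the energies of $N$ confined, rarely colliding
  hard balls. It is of non-gradient type, and its jump rates are neither
  bounded nor bounded away from zero.

  We prove that its worst-case total variation distance to equilibrium
  drops from $1$ to $0$ at time $(1+o(1))\,N^2\log N/(2\pi^2D)$, where $D$
  is the Green--Kubo diffusion coefficient. The square root rates are not
  modified. For a general class of reversible energy exchange chains we
  prove that, over initial laws of relative entropy at most $N^\beta$,
  $0<\beta\le1$, there is a cutoff at $\beta$ times this time.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and related works}

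One route from mechanics to heat conduction passes through a stochastic
model. In the billiard lattices of Gaspard and Gilbert \cite{GG08,GG09} each
hard ball is confined to a cell and only rarely hits a neighbor. These
authors argued that the energies then form a Markov jump process, in which
two neighbors interact at a rate comparable to the square root of their total
energy. We call the version on a one-dimensional lattice the \emph{billiard
chain}.

Grigo, Khanin and Sz\'asz \cite{GKS} asked how the convergence to equilibrium
of such chains depends on their length $N$. They obtained a spectral gap of
order $N^{-2}$ for rates bounded away from zero, and Sasada \cite{S15}
extended this to the square root rates. For constant rates on general graphs
see \cite{KQS}. A spectral gap, however, does not say when a system started
from a given configuration becomes indistinguishable from equilibrium. That
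is measured by the total variation mixing time. One speaks of \emph{cutoff}
when, to leading order, this time does not depend on the precision required.

Cutoff for diffusive conservative systems was established by Lacoin \cite{L}
for the exclusion process on a segment, matching the lower bound of Wilson
\cite{Wi}. Recent extensions include \cite{C,HKS,TY}. The result closest to
ours is due to Caputo, Labb\'e and Lacoin \cite{CLL20}, see also
\cite{CLL22}. They proved cutoff for energy exchange at a constant rate with
a log-concave Beta redistribution. In all these models the mean profile
solves a closed linear equation, which supplies explicit eigenfunctions.

The billiard chain has no such structure. Its current is not a gradient
\cite{S16}, and its diffusion coefficient $D$ is known only through a
variational problem in infinitely many variables. Cold regions evolve
arbitrarily slowly. There is also no logarithmic Sobolev inequality, because
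the generator is bounded and the invariant measure has no atoms. We prove
that the billiard chain nevertheless has a cutoff, at time
\begin{equation}\label{tN}
  t_N=\frac{N^2\log N}{2\pi^2D}\;.
\end{equation}
We know of no earlier result giving even the order of its mixing time.

\subsection{Description of the model}

We use the setting of \cite{GKS} with mean energy one. The state space is
$\cS_N=\{x\in(0,\infty)^N:\sum_ix_i=N\}$, and we put $s_i=x_i+x_{i+1}$. For
$0<\alpha<1$ the map $T_{i,\alpha}$ replaces $(x_i,x_{i+1})$ by
$(\alpha s_i,(1-\alpha)s_i)$. The process $\X(t)$ has generator
\[
  \cL g(x)=\sum_{i=1}^{N-1}\int q(x_i,x_{i+1},d\alpha)\,
  [g(T_{i,\alpha}x)-g(x)]\;,
\]
where $q(a,b,\cdot)$ is a measurable kernel on $(0,1)$ of total mass
$\Lambda(a,b)$. Fix $\gamma>0$ and let $\B$ be the Beta$(\gamma,\gamma)$ law.
Our standing assumptions are the following.
\begin{itemize}
\item[(A1)] For every $s>0$ the measure
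  $\B(d\alpha)\,q(\alpha s,(1-\alpha)s,d\alpha')$ is symmetric in
  $\alpha,\alpha'$.
\item[(A2)] There are $m\in[0,1]$ and $c_0>0$ such that
  $q(a,b,\cdot)\ge c_0(a+b)^m\,\B$ and
  $\Lambda(a,b)\le c_0^{-1}(1+a+b)^m$.
\end{itemize}

Let $\nu$ be the law of independent Gamma variables $(x_i)_{i\in\mathbb Z}$
with shape $\gamma$ and mean $1$. Let $\pi_N$ be the law of $(x_1,\dots,x_N)$
conditioned on $\cS_N$. By (A1) it is reversible. The diffusion coefficient
is defined by the variational Green--Kubo formula
\begin{equation}\label{GK}
  D=\frac\gamma2\inf_F\int\nu(dx)\int q(x_0,x_1,d\alpha)
  \Big[x_1'-x_1+\sum_{j\in\mathbb Z}\big(\tau_jF(x')-\tau_jF(x)\big)\Big]^2 .
\end{equation}
Here $x'=T_{0,\alpha}x$, $\tau_j$ is the shift by $j$, and $F$ ranges over
bounded local functions. We will see that $D>0$, and we set $\kappa=\pi^2D$.

For an initial law $\mu$ we write $\Prob_\mu$ for the law of the process and
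$\mu_t$ for the law of $\X(t)$. Distances between laws are in total
variation, with values in $[0,1]$. We denote by $\cM(K)$ the set of
probability measures $\mu\le e^K\pi_N$. Constants $c,C,C_1,\dots$ depend only
on the kernel. Constants such as $C_\eta$ or $C'$ may also depend on
parameters that are fixed as $N\to\infty$, and $N$ is always large in terms
of these parameters.

\subsection{Outline of the paper}

There are two main results. Theorem~\ref{thm_general} needs only (A1) and
(A2). It gives cutoff at $\beta t_N$ over initial laws of relative entropy at
most $N^\beta$. Theorem~\ref{thm_worst} gives cutoff at $t_N$ over all
initial configurations, under further conditions on $q$. In
Section~\ref{sec_example} we verify all the conditions for the billiard chain
and obtain Theorem~\ref{thm_billiard}.

The strategy is to follow the exponent $K$ in the bound $\mu_t\in\cM(K)$,
allowing small errors in total variation. Section~\ref{sec_ineq} derives from
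Sasada's gap a Nash inequality, by which $K$ is controlled, up to a constant
factor, by a few macroscopic averages of the energy.
Section~\ref{sec_current} decomposes the current. In
Section~\ref{sec_general} we deduce that these averages follow the linear
heat equation with coefficient $D$, on the scale $\sqrt K$ of moderate
deviations. A time $TN^2$ therefore replaces $K$ by $Ce^{-2\kappa T}K$. Since
$T$ is arbitrary, the unknown constant $C$ does not affect the rate.

A deterministic initial state has infinite entropy and may be almost frozen
on most of the chain. Section~\ref{sec_worst} handles it by comparison with
slightly warmer states. This uses a monotone coupling, which the billiard
chain turns out to possess.

Several ideas are borrowed. Section~\ref{sec_current} adapts Varadhan's
characterization of closed forms \cite{V,KL} to our rates. See \cite{H} for a
diffusion conserving energy, and \cite{Sh} for a Thomson-type principle for
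diffusion coefficients. Our use of a Nash inequality follows \cite{Wa,GMT}.
Exponential estimates on the moderate scale appear in \cite{GQ}.

\section{Functional inequalities}
\label{sec_ineq}

In this section $\E$, $\|\cdot\|$ and $\|\cdot\|_1$ are the expectation and
the $L^2$ and $L^1$ norms for $\pi_N$. For an interval $J$ let
$\langle\cdot\rangle_J$ be the average over its sites, and let
$\rho_J=\langle x\rangle_J$. Let $E_J$ be the conditional expectation given
$\rho_J$ and the energies outside $J$, and let $E_i=E_{\{i,i+1\}}$. Under
this conditioning $(x_i)_{i\in J}$ has the law of
$\rho_J\,y/\langle y\rangle_J$ with $y\sim\nu$. Put
\[
  \cD_i(g)=\frac12\,\E\int q(x_i,x_{i+1},d\alpha)\,[g(T_{i,\alpha}x)-g(x)]^2,
  \qquad \cD_J=\sum_{i,i+1\in J}\cD_i\;,
\]
and $\cD=\cD_{\{1,\dots,N\}}$. By (A2),
\begin{equation}\label{edge}
  \|s_i^{m/2}(g-E_ig)\|^2\le C\,\cD_i(g)\;.
\end{equation}
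By \cite[Theorem 1]{S15}, the chain with kernel $(a+b)^m\B$ on $k$ sites with
mean energy $\rho$ has spectral gap at least $c\rho^mk^{-2}$, for all
$k\ge2$ and $\rho>0$. Hence
\begin{equation}\label{gap}
  \E[\rho_J^m\,(g-E_Jg)^2]\le C|J|^2\,\cD_J(g)\;.
\end{equation}
Both inequalities also hold under $\nu$.

We record two consequences. Suppose that $0\le v\le M$, that $v$ vanishes
unless $\rho_J\ge R$, and that $E_Jv\le p$. From
$g^2\le2(E_Jg)^2+2(g-E_Jg)^2$ we get
\begin{equation}\label{local}
  \E[vg^2]\le2p\,\|g\|^2+CMR^{-m}|J|^2\,\cD_J(g)\;.
\end{equation}
Next let $\sigma_i$ swap $x_i$ and $x_{i+1}$, and suppose
$F_i\circ\sigma_i=-F_i$. Then $\E[F_ig^2]=\E[F_i\,g\,(g-g\circ\sigma_i)]$.
Since $E_ig$ is invariant under $\sigma_i$, \eqref{edge} gives
\begin{equation}\label{ibp}
  \Big|\sum_{i,i+1\in J}\E[F_ig^2]\Big|
  \le C\,\cD_J(g)^{1/2}\,
  \E\Big[g^2\sum_{i,i+1\in J}s_i^{-m}F_i^2\Big]^{1/2}.
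\end{equation}

\subsection{Flat profiles}

Let $\ell=\lceil\log^2N\rceil$. We fix a partition of $\{1,\dots,N\}$ into
intervals $W$ of length between $\ell$ and $2\ell$, called \emph{cells}. The
set of flat configurations is
\[
  \Omega=\{x:|\rho_W-1|\le\tfrac12\text{ for all cells }W\}\;.
\]
We first control the bounded observable $\psi(z)=z\wedge1$.

\begin{lemma}[Cell averages of $\psi$]\label{lem_soft}
  Fix $\eta\in(0,1)$. Let $R\ge1$, let $J$ be a union of cells forming an
  interval, and put
  $Z_W=\langle\psi(x/R)\rangle_W-\langle\psi(x/R)\rangle_J$. Then
  \[
    \E\big[g^2;\ \rho_J\le2,\ \max_{W\subset J}|Z_W|>\eta\big]
    \le C_\eta|J|R^{-1-m}\,\cD_J(g)+N^{-10}\|g\|^2 .
  \]
\end{lemma}
\begin{proof}
  We may assume $g=0$ on $\{\rho_J>2\}$. We treat $\max Z_W>\eta$; the other
  sign is identical. With $\theta=c\eta\ell$ and $c$ small, put
  \[
    p_W=\frac{e^{\theta Z_W}}{e^{\theta\eta}+\sum_{W'\subset J}e^{\theta Z_{W'}}}\;,
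    \qquad p=\sum_{W\subset J}p_W\;.
  \]
  Then $p\ge\frac12$ on the event in question. Since
  $p_W\le e^{-\theta\eta/2}$ when $Z_W<\eta/2$, we have
  $\sum p_WZ_W\ge\frac\eta2p-2Ne^{-\theta\eta/2}$.

  Let $\Delta_i=\psi(x_i/R)-\psi(x_{i+1}/R)$. Summation by parts gives
  $Z_W=\sum_i\Phi_i^W\Delta_i$ with constants $|\Phi_i^W|\le1$. So
  $\sum p_WZ_W=\sum_iG_i\Delta_i$, where $G_i=\sum_Wp_W\Phi^W_i$ and
  $|G_i|\le p$. The swap $\sigma_i$ changes the vector $(p_W)$ only if $i$
  and $i+1$ lie in different cells $W',W''$. In that case it changes it by at
  most $C(\theta/\ell)(p_{W'}+p_{W''})$ in $\ell^1$. Thus
  $\bar G_i=\frac12(G_i+G_i\circ\sigma_i)$ satisfies $|\bar G_i|\le2p$ and
  $\sum_i|G_i-\bar G_i|\le\frac\eta4p$.

  Finally $\Delta_i^2\le(s_i/R)^{1+m}$, so
  $\sum_is_i^{-m}\Delta_i^2\le4|J|R^{-1-m}$ on the support of $g$. Applying
  \eqref{ibp} to $F_i=\bar G_i\Delta_i$ yields
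  \[
    \tfrac\eta4\,\E[pg^2]\le
    C\big(|J|R^{-1-m}\,\cD_J(g)\,\E[pg^2]\big)^{1/2}
    +2Ne^{-\theta\eta/2}\|g\|^2,
  \]
  which implies the claim.
\end{proof}

\begin{proposition}[Cost of a non-flat profile]\label{prop_flat}
  Fix $\eta>0$. If $J$ is as above and $|J|\ge\ell^2$, then
  \begin{equation}\label{flat}
    \E\big[g^2;\ \tfrac12\le\rho_J\le2,\
    \max_{W\subset J}|\rho_W-\rho_J|>\eta\big]
    \le C_\eta|J|\,\cD_J(g)+N^{-9}\|g\|^2 .
  \end{equation}
  Moreover, there is a constant $R_0$ such that for $R_0\le R\le N$
  \begin{equation}\label{hot}
    \E\big[g^2;\ \max_W\rho_W\ge R\big]
    \le C\ell^2NR^{-1-m}\,\cD(g)+N^{-9}\|g\|^2 .
  \end{equation}
\end{proposition}
\begin{proof}
  The function $\Psi(\rho)=\int\psi(\rho y_0)\,\nu(dy)$ is continuous and
  strictly increasing. Given $\eta'>0$ and $R\ge1$, call $W$ atypical if
  $|\langle\psi(x/R)\rangle_W-\Psi(\rho_W/R)|>\eta'$. We have
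  $|\psi(z)-\psi(z')|\le|\log(z/z')|$. The Chernoff bounds for
  $\langle y\rangle_W$ and $\langle\psi(\rho_Wy/R)\rangle_W$ therefore show
  that $W$ is atypical with $E_W$-probability at most $4e^{-c_{\eta'}\ell}$,
  uniformly in $\rho_W$ and $R$.

  For \eqref{flat} take $R=1$. An atypical cell has $\rho_W\ge\eta'$, since
  both terms in the definition lie in $[0,\rho_W]$. So \eqref{local} bounds
  the contribution of the event that some cell of $J$ is atypical.
  Lemma~\ref{lem_soft} bounds that of $\max|Z_W|>\eta'$. Outside these events
  the numbers $\Psi(\rho_W)$ differ by at most $4\eta'$, and $\Psi(\rho_J)$
  lies between the extreme ones. For small $\eta'$ this forces
  $|\rho_W-\rho_J|\le\eta$.

  For \eqref{hot} take $J=\{1,\dots,N\}$ and $\eta'=1/R_0=\Psi(1)/4$. By
  \eqref{local}, atypical cells with $\rho_W\ge R$ contribute at most
  $CR^{-m}\ell^2\cD(g)+N^{-10}\|g\|^2$. A typical cell with $\rho_W\ge R$ has
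  $Z_W\ge\Psi(1)-\eta'-1/R>\eta'$, and Lemma~\ref{lem_soft} applies.
\end{proof}

\begin{corollary}[Averages of local functions]\label{cor_lln}
  Fix $\eta>0$ and a local function $v$ with $0\le v\le C'(1+s_0)^{2+m}$.
  Then, summing over the translates that fit in the chain,
  \[
    \E\Big[g^2\,\frac1N\sum_i\tau_iv\Big]
    \le(2\nu(v)+\eta)\,\|g\|^2+N\ell^5\,\cD(g)\;.
  \]
\end{corollary}
\begin{proof}
  Each $\tau_iv$ depends only on a union $J$ of two adjacent cells. As
  $|J|\to\infty$ and $\rho_J\to1$, the conditional density of a fixed number
  of coordinates converges pointwise to their density under $\nu$, and all
  moments stay bounded. Hence there is $\eta'\in(0,\frac12)$ such that
  $E_J\tau_iv\le\nu(v)+\eta/4$ when $|\rho_J-1|\le\eta'$. By \eqref{local},
  the event $\max|\rho_W-1|\le\eta'$ contributes at most
  $(2\nu(v)+\eta/2)\|g\|^2+C'\ell^5\cD(g)$.

  On the complement we use
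  $N^{-1}\sum\tau_iv\le C'\ell^2(\max\rho_W)^{1+m}$. Apply \eqref{flat} when
  $\max\rho_W\le R_0$, and \eqref{hot} on each dyadic range above $R_0$. The
  total is at most $C'\ell^4N\log N\,\cD(g)+N^{-6}\|g\|^2$.
\end{proof}

\subsection{A Nash inequality}

Let $\cP_n$ be the partition of the chain into $n$ intervals with cut points
$\lfloor jN/n\rfloor$, and put
\[
  Q_n(x)=\sum_{I\in\cP_n}|I|\,(\rho_I-1)^2 .
\]
The next lemma rests on the observation that equilibrating two staggered
families of blocks, one after the other, produces a bounded density.

\begin{lemma}[Staggered blocks]\label{lem_stagger}
  For even $n\le N^{2/3}$ and $z\ge0$,
  \[
    \|g\|^2\le C\,\E[g^2;\ \Omega^c\cup\{Q_n>z\}]
    +C(N/n)^2\,\cD(g)+e^{C(n+z)}\|g\|_1^2\;.
  \]
\end{lemma}
\begin{proof}
  Put $L=N/n$ and $f=g\one_{\Omega\cap\{Q_n\le z\}}$. On $\Omega$ every
  $I\in\cP_n$ has $\rho_I\in[\frac14,2]$. For $0<j<n$ let $u_j$ be the total
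  energy of the first $j$ intervals. Let $\Pi$ and $\Pi'$ be the conditional
  expectations given $u=(u_j)_{j\text{ even}}$ and
  $u'=(u_j)_{j\text{ odd}}$, respectively.

  Given $u$, the blocks between consecutive even cut points are independent.
  The event that all of them have mean energy at least $\frac14$ is
  determined by $u$ and contains $\Omega$. On it, the Efron--Stein inequality
  and \eqref{gap} bound the integral of $(g-\Pi g)^2$ by $CL^2\cD(g)$. Hence
  $\|f-\Pi f\|^2\le CL^2\cD(g)+2\|g-f\|^2$, and likewise for $\Pi'$. Also
  \[
    \|f\|^2\le\E[\Pi f\,\Pi'f]+\tfrac32\|f-\Pi f\|^2+\tfrac32\|f-\Pi'f\|^2 .
  \]
  It remains to bound the first term. Writing $p$ for Lebesgue densities,
  \[
    \E[\Pi f\,\Pi'f]=\iint f(x)f(\tilde x)\,
    \frac{p(u(x)\,|\,u'(\tilde x))}{p(u(x))}\,\pi_N(dx)\,\pi_N(d\tilde x)\;.
  \]

  Given $u'$, the coordinates of $u$ are independent. Each is a Beta variable
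  with parameters $\gamma L+O(1)$, rescaled to an interval of length at least
  $cL$ when $\tilde x\in\Omega$. So the numerator is at most
  $(C/\sqrt L)^{n/2-1}$. The denominator equals
  $\prod_{J\in\cP_{n/2}}p_{|J|}(|J|\rho_J)/p_N(N)$, where $p_k$ is the density
  of $x_1+\dots+x_k$ under $\nu$. By Stirling's formula
  \[
    p_k(k\rho)\asymp k^{-1/2}\rho^{-1}e^{-\gamma k(\rho-1-\log\rho)} .
  \]
  Since $Q_{n/2}\le Q_n$, the denominator is at least
  $(c/\sqrt L)^{n/2}\sqrt N\,e^{-Cz}$ on the support of $f$. The ratio is
  therefore at most $e^{C(n+z)}$.
\end{proof}

\begin{proposition}[Nash inequality]\label{prop_nash}
  There are $c_1,C_1>0$ such that the following holds for every fixed
  $n_0\ge1$. If $1\le K\le c_1N$, $N^2\cD(g)\le K\|g\|^2$, and $g\neq0$
  vanishes outside $\{Q_{n_0}\le z\}$, then
  \[
    \log\frac{\|g\|^2}{\|g\|_1^2}\le
    C_1\Big(z+\frac K{n_0}+\sqrt K+n_0\Big)\;.
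  \]
\end{proposition}
\begin{proof}
  Let $\|g\|=1$ and $c_1\le1$, so that $N\cD(g)\le1$. Let $M$ be a large
  constant, and let $n$ be the smallest multiple of $2n_0$ above $M\sqrt K$.
  The event $\Omega'=\{\sum x_i^4\le MN\}$ is invariant under all swaps. By
  \eqref{local} on the cell of $i$ we have $\E[x_i^4g^2;\Omega]\le C$.
  Together with \eqref{flat} this gives
  \begin{equation}\label{good}
    \E[g^2;\ (\Omega\cap\Omega')^c]\le C\,(c_1+1/M)\;.
  \end{equation}
  Write $x_j^2-N^{-1}\sum x_i^2=\sum_i\Phi_i(x_i^2-x_{i+1}^2)$ with constants
  $|\Phi_i|\le1$. Then \eqref{ibp} shows $\E[x_j^2g^2;\Omega']\le C_M$ for
  every $j$.

  Let $A$ be the block averaging over $\cP_n$ minus that over $\cP_{n_0}$.
  This is an orthogonal projection of $\mathbb R^N$, and
  \[
    Q_n-Q_{n_0}=|Ax|^2=\sum_iG_i\,(x_i-x_{i+1})\;,\qquad
    G_i=\sum_{j\le i}(Ax)_j\;.
  \]
  As $Ax$ sums to zero on each interval of $\cP_{n_0}$, we have
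  $G_i^2\le(2N/n_0)|Ax|^2$. The difference $G_i-G_i\circ\sigma_i$ equals
  $x_i-x_{i+1}$ if $i$ is a cut point of $\cP_n$ but not of $\cP_{n_0}$, and
  vanishes otherwise. Apply \eqref{ibp} to
  $F_i=\frac12(G_i+G_i\circ\sigma_i)(x_i-x_{i+1})\one_{\Omega'}$. For
  $S=\E[|Ax|^2g^2;\Omega']$ we obtain
  \[
    S\le C_M\,n+C_M\,\cD(g)^{1/2}\,(N^2S/n_0+N)^{1/2},
  \]
  and hence $S\le C_M(n+K/n_0)$.

  Now use Lemma~\ref{lem_stagger} with $z+MC_M(n+K/n_0)$ in place of $z$. By
  \eqref{good} and Markov's inequality its first two terms add up to at most
  $\frac12$, if $M$ is large and $c_1$ is small. These choices do not depend
  on $n_0$.
\end{proof}

\begin{corollary}[Decay at a non-optimal rate]\label{cor_crude}
  Let $f_t$ be the density of $\mu_t$ with respect to $\pi_N$, with
  $f_0\in L^2$. Then $\cR(t)=\log\|f_t\|^2$ satisfies
  $\cR'\le-cN^{-2}\min(\cR,N)$.
\end{corollary}
\begin{proof}
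  We have $\cR'=-2k/N^2$ with $k=N^2\cD(f_t)/\|f_t\|^2$. If $k\le c_1N$,
  Proposition~\ref{prop_nash} with $n_0=1$ and $z=0$ gives
  $\cR\le C\max(k,1)$. By \eqref{gap} we also have $k\ge c(1-e^{-\cR})$.
\end{proof}

\section{Decomposition of the energy current}
\label{sec_current}

In this section all integrals refer to $\nu$. Consider the image of
$\frac12\nu(dx)\,q(x_i,x_{i+1},d\alpha)$ under
$(x,\alpha)\mapsto(x,x')=(x,T_{i,\alpha}x)$. It is symmetric by (A1). Let
$\cH_i$ be the Hilbert space of antisymmetric functions of $(x,x')$ that are
square integrable for it. With $\nabla_iG=G(x')-G(x)$ we have
$\|\nabla_iG\|^2=\cD_i(G)$.

A \emph{flow} on a finite interval $J$ is a family
$\omega=(\omega_i)_{i,i+1\in J}$, where $\omega_i\in\cH_i$ depends only on
the coordinates in $J$. Its divergence is
\[
  \Div\omega(x)=-\sum_i\int q(x_i,x_{i+1},d\alpha)\,\omega_i(x,T_{i,\alpha}x)\;.
\]
Thus $\Div$ is the adjoint of $\nabla$, and $\Div\nabla=-\cL_J$, where
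$\cL_J$ is the generator on $J$. We will use the following elements of
$\cH_0$:
\[
  \se=x_1'-x_1\;,\quad
  dF=\sum_i\tau_{-i}\nabla_iF\;,\quad
  \bar\omega=\sum_i\tau_{-i}\omega_i\;,\quad
  \zeta=2\,\se\,\frac{d\B}{dq(x_0,x_1,\cdot)}(\alpha)\;.
\]
The density in $\zeta$ is symmetric in $(x,x')$, being a ratio of symmetric
measures. By (A2) we have $|\zeta|\le C(1+s_0)$, and $\Div\zeta=x_1-x_0$.
Consequently
\begin{equation}\label{zeta}
  \langle\zeta,\se\rangle=1/\gamma\;,\qquad
  \langle\zeta,dF\rangle=\sum_i\E[(x_{i+1}-x_i)F]=0\;.
\end{equation}
Since \eqref{GK} reads $D=\gamma\inf_F\|\se+dF\|^2$, it follows that $D>0$.

Let $\mathcal E$ be the closure of the space of all $dF$ with $F$ bounded and
local. Let $\mathcal Z$ be the closure of the space of all $\bar\omega$ with
$\omega$ a bounded flow of zero divergence.

\begin{lemma}[Closed forms]\label{lem_closed}
  If $\xi\in\cH_0$ is orthogonal to $\mathcal Z$, then
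  $\xi\in\mathcal E+\mathbb R\,\se$.
\end{lemma}
\begin{proof}
  Let $\|\xi\|=1$. We write $\sP_J$ for integration over the coordinates
  outside $J$.

  \emph{Step 1: a potential in finite volume.}
  Let $J=[-2n,2n]$ and $\Theta=\one\{\frac12\le\rho_J\le2\}$. On
  $\{\Theta=1\}$ the chain on $J$ satisfies a Doeblin condition, uniformly in
  $\rho_J$. To see this, measure energy in units of $\rho_J$ and pick a site
  with energy at least $1$. Carry its energy to the right end and then to the
  left end, each exchange passing on a fraction at least $1-\eta$ of the
  energy of the pair, with $\eta$ small in terms of $n$. Then sweep from left
  to right, leaving an energy in $[\frac14,\frac12]$ at each site but the
  last. All pairs used have energy at least $\frac12$, and at least $1$ in
  the last sweep. By (A2), the law at time one dominates a fixed multiple of
  Lebesgue measure on $[\frac14,\frac12]^{|J|-1}$.

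  Hence $\cL_J^{-1}$ is bounded in $L^\infty$, and by \eqref{gap} in $L^2$,
  on functions $h=\Theta h$ with $E_Jh=0$. Among flows supported on
  $\{\Theta=1\}$, the orthogonal projection onto those of zero divergence is
  $\omega\mapsto\omega+\nabla\cL_J^{-1}\Div\omega$, and it preserves
  boundedness. The flow $(\Theta\sP_J\tau_i\xi)_i$ is therefore orthogonal to
  the projection of every bounded flow, so its own projection vanishes. This
  gives $G=\Theta G$ with $E_JG=0$ and
  \[
    \nabla_iG=\Theta\,\sP_J\tau_i\xi\qquad(i,i+1\in J)\;.
  \]
  In particular $\cD_i(G)\le1$ for these $i$, and $\|G\|^2\le Cn^3$ by
  \eqref{gap}.

  \emph{Step 2: the boundary terms are bounded.}
  Put $G_k=\sP_{[-k,k]}G$. Martingale increments are orthogonal, so there is
  $k\in[n,2n]$ with $\|G_k-G_{k-2}\|\le Cn$. Then
  \[
    V=G_k-\sP_{[-k,k-1]}G\;,\qquad V'=\sP_{[-k,k-1]}G-\sP_{[-k,k-2]}G
  \]
  have norm at most $Cn$. We claim that $\|x_k^{m/2}V\|\le Cn$. Splitting a
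  function $h$ as $E_ih+(h-E_ih)$ and using \eqref{edge}, we find
  \begin{align*}
    \|x_{i+1}^{m/2}h\|&\le\|x_i^{m/2}h\|+C\,\cD_i(h)^{1/2},\\
    \|s_i^{m/2}h\|&\le C\|(x_i\wedge x_{i+1})^{m/2}h\|+C\,\cD_i(h)^{1/2}.
  \end{align*}
  For $-k\le i\le k-2$ we have $\cD_i(V)\le1$. So the first inequality gives
  $\|x_{k-1}^{m/2}V\|\le\|x_j^{m/2}V\|+Cn$ for $-k\le j<k$. The average of
  $x_j^m$ over these $j$ is bounded on the support of $V$. Hence
  $\|x_{k-1}^{m/2}V\|\le Cn$. Next, $\cD_{k-1}(V+V')=\cD_{k-1}(G_k)\le1$, so
  the second inequality gives
  \[
    \|x_k^{m/2}(V+V')\|\le C\|x_{k-1}^{m/2}V\|+C\|x_k^{m/2}V'\|+C\;.
  \]
  Since $V'$ does not depend on $x_k$, the claim follows.

  \emph{Step 3: the limit.}
  Let $F_n=G_k/(2k)$. Truncation and dominated convergence show that
  $dF_n\in\mathcal E$. The edges $-k\le i<k$ contribute to $dF_n$ the average
  of $\tau_{-i}\sP_{[-k,k]}(\Theta\tau_i\xi)$. This tends to $\xi$ in norm,
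  by the law of large numbers and martingale convergence. The edge $i=k$
  contributes $\nabla_0h_n$, where $h_n=\tau_{-k}V/(2k)$ depends on
  $(x_j)_{j\le0}$. By Step 2, a subsequence of $h_n$ converges weakly in
  $L^2((1+x_0^m)\nu)$ to some $h$. By (A2), $\nabla_0h_n\to\nabla_0h$ weakly
  in $\cH_0$.

  For $i\le-2$ we have $\cD_i(h_n)\to0$, hence $h=E_ih$. Thus $h$ is
  invariant under finite permutations of $(x_j)_{j<0}$. By the
  Hewitt--Savage law, $h=h(x_0)$. Now let $\chi(x_{-1},x_0)$ be smooth with
  compact support in $(0,\infty)^2$. Let $\varphi$ be
  $\partial_0(\partial_0-\partial_{-1})\chi$ divided by the density of
  $(x_{-1},x_0)$. Then $\varphi$ has mean zero in $x_0$, and
  $E_{-1}\varphi=0$. By \eqref{edge},
  \[
    \E[\varphi h_n]=\frac1{2k}\,\E[\varphi\,(1-E_{-1})\tau_{-k}G_k]\to0\;.
  \]
  This says that $h''=0$ as a distribution, so $\nabla_0h\in\mathbb R\,\se$.

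  The edge $i=-k-1$ is treated in the same way, with the same $k$. As
  $\mathcal E$ is weakly closed, the proof is complete.
\end{proof}

\begin{proposition}[Decomposition of the current]\label{prop_dec}
  For every $\eta>0$ there are a bounded local function $F$ and a bounded
  flow $\omega$ with $\Div\omega=0$ such that
  \[
    \se+dF=D\zeta+\bar\omega+r\;,\qquad\|r\|\le\eta\;.
  \]
  The remainder $r$ is local and satisfies $|r|\le C_\eta(1+s_0)$.
\end{proposition}
\begin{proof}
  Let $\xi$ be the projection of $\se$ on $\mathcal E^\perp$. Then
  $\langle\xi,\se\rangle=\|\xi\|^2=D/\gamma$. By \eqref{zeta}, $\xi-D\zeta$
  is orthogonal to $\mathcal E+\mathbb R\,\se$. By Lemma~\ref{lem_closed} it
  lies in $\mathcal Z$. Now approximate $\xi-\se$ by $dF$, and $\xi-D\zeta$
  by $\bar\omega$.
\end{proof}

\section{Cutoff in the general case}
\label{sec_general}

We return to $\pi_N$ and recall three elementary facts. First, if $y\sim\nu$
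and $\bar y$ is the mean of $y_1,\dots,y_N$, then $y/\bar y$ has law $\pi_N$
and is independent of $\bar y$. By Jensen's inequality,
\begin{equation}\label{static}
  \E\,e^{\phi\cdot x}\le\int e^{\phi\cdot y}\,\nu(dy)\le e^{|\phi|^2/\gamma}
  \qquad\text{if }\sum_i\phi(i)=0,\quad\max_i|\phi(i)|\le\frac\gamma2\;.
\end{equation}
In particular, if $\max|\phi(i)|=O(N^{-1/2})$, then $\phi\cdot x$ obeys the
corresponding Gaussian tail bound for deviations $o(\sqrt N)$. Second, the
total jump rate is at most $CN$, so
\begin{equation}\label{hit}
  \Prob_{\pi_N}(\X(s)\in A\text{ for some }s\le t)\le(1+CNt)\,\pi_N(A)\;.
\end{equation}
Third, the relative entropy $H(\mu_t|\pi_N)$ decreases at rate at least
$4\cD(\sqrt{f_t})$, so
\begin{equation}\label{production}
  \int_0^\infty\cD(\sqrt{f_t})\,dt\le K\qquad\text{for }\mu\in\cM(K)\;.
\end{equation}

\subsection{Evolution of the Fourier modes}

The vectors $\phi_j(i)=\sqrt{2/N}\cos(\pi j(i-\frac12)/N)$, $1\le j<N$, form
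an orthonormal basis of the vectors with sum zero. Put
$Y_j(x)=\phi_j\cdot x$.

\begin{proposition}[Linearized heat equation]\label{prop_modes}
  Fix $j\ge1$ and $T,\delta,\eps>0$. If $N^\eps\le K\le N^{1-\eps}$ and
  $\mu\in\cM(K)$, then
  \[
    \Prob_\mu\Big(\sup_{t\le T}
    \big|Y_j(\X(tN^2))-e^{-\kappa j^2t}\,Y_j(\X(0))\big|>\delta\sqrt K\Big)
    \le C'N^{-\eps}.
  \]
\end{proposition}
\begin{proof}
  Write $Y=Y_j$ and $\phi_i'=\phi_j(i+1)-\phi_j(i)$. Then
  $\phi'_0=\phi'_N=0$, $|\phi'_i|\le C_jN^{-3/2}$ and
  $|\phi'_{i+1}-\phi_i'|\le C_jN^{-5/2}$. Moreover
  \[
    D\sum_i\phi'_i\,(x_{i+1}-x_i)=\lambda Y\;,\qquad
    \lambda=4D\sin^2\frac{\pi j}{2N}\;.
  \]
  Take $F,\omega,r$ from Proposition~\ref{prop_dec}, with $\eta$ to be
  chosen. Summing over the translates that fit in the chain, set
  \[
    \tilde Y=Y+\sum_p\phi'_p\,\tau_pF\;,\qquad
    \hat\omega=\sum_p\phi'_p\,\tau_p\omega\;,\qquad
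    U_i=\nabla_i\tilde Y-D\phi'_i\,\tau_i\zeta-\hat\omega_i\;.
  \]
  Then $|\tilde Y-Y|\le C'N^{-1/2}$. A local identity that holds
  $\nu$-almost surely also holds $\pi_N$-almost surely. So
  $\Div\hat\omega=0$, and
  \begin{equation}\label{drift}
    -\cL\tilde Y=\lambda Y+V\;,\qquad V=\Div U\;.
  \end{equation}

  Since $\nabla_iY=\phi'_i\,\tau_i\se$, we have
  $U_i=\phi'_i\,\tau_ir+O(N^{-5/2})$, except on a bounded number of edges
  near the ends. There $|U_i|\le C'N^{-5/2}(1+s_i)$. By
  Corollary~\ref{cor_lln}, the function
  $\Gamma=\sum_i\int q(x_i,x_{i+1},d\alpha)\,U_i^2$ satisfies
  \[
    \E[\Gamma g^2]\le C_jN^{-2}\big(\eta^2\|g\|^2+N\ell^5\,\cD(g)\big)\;,
  \]
  with $C_j$ independent of $\eta$. By reversibility and the Cauchy--Schwarz
  inequality, $|\E[Vg^2]|\le(2\cD(g)\,\E[\Gamma g^2])^{1/2}$. Take
  $\theta=\pm4\sqrt K/\delta$. Since $\theta^2\ell^5/N\to0$, we obtain
  \[
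    \theta\,\E[Vg^2]-\cD(g)\le\theta^2\,\E[\Gamma g^2]-\tfrac12\cD(g)
    \le C_j\theta^2\eta^2N^{-2}\|g\|^2 .
  \]
  This bounds the top of the spectrum of $\cL+\theta V$. By the Feynman--Kac
  formula, for $t\le TN^2$,
  \[
    \Prob_{\pi_N}\Big(\Big|\int_0^tV(\X(s))\,ds\Big|>\delta\sqrt K\Big)
    \le2e^{-4K+C_jT\theta^2\eta^2}\le2e^{-3K},
  \]
  if $\eta$ is small in terms of $j,T,\delta$. We have $|V|\le C'\sqrt N$ and
  $\Prob_\mu\le e^K\Prob_{\pi_N}$. Take a union bound over a time grid of
  mesh $1/N$. Outside $\Prob_\mu$-probability $e^{-K}$, the integral is then
  at most $2\delta\sqrt K$ in absolute value for all $t\le TN^2$.

  Let $M_t$ be the Dynkin martingale of $\tilde Y$. Since
  $|\nabla_i\tilde Y|\le C'N^{-3/2}(1+s_i)$, Corollary~\ref{cor_lln} and
  \eqref{production} give
  \[
    \E_\mu M_{TN^2}^2\le
    C'N^{-2}\int_0^{TN^2}\big(1+N\ell^5\cD(\sqrt{f_t})\big)\,dt\le C'.
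  \]
  By Doob's inequality and \eqref{drift}, outside probability $C'/K$,
  \[
    \sup_{t\le TN^2}\Big|Y(\X(t))-Y(\X(0))+\lambda\int_0^tY(\X(s))\,ds\Big|
    \le4\delta\sqrt K\;.
  \]
  Solving this linear equation gives
  $|Y(\X(t))-e^{-\lambda t}Y(\X(0))|\le8\delta\sqrt K$. Finally
  $N^2\lambda=\kappa j^2+O(N^{-2})$, $|Y|\le\sqrt{2N}$, and $\delta$ is
  arbitrary.
\end{proof}

\subsection{Decay of the density}

\begin{proposition}[One step of the iteration]\label{prop_step}
  There is a constant $C_2$ such that the following holds for all fixed
  $T\ge1$ and $\eps>0$. Let $N^\eps\le K\le N^{1-\eps}$, $\mu\in\cM(K)$ and
  $\mu(|Y_1|>b)\le N^{-\eps}$. Then $\mu_{TN^2}$ is within $C'N^{-\eps}$ of
  $\cM(C_2z)$, where
  \[
    z=e^{-2\kappa T}b^2+e^{-8\kappa T}K\;.
  \]
\end{proposition}
\begin{proof}
  Let $n_0=\lceil e^{8\kappa T}\rceil$. For $I\in\cP_{n_0}$ let $h_I$ be the
  projection of $|I|^{-1/2}\one_I$ on the modes $j>j_0$. Then
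  \[
    Q_{n_0}\le2\sum_{j\le j_0}Y_j^2+2\sum_{I\in\cP_{n_0}}(h_I\cdot x)^2 .
  \]
  From $|\one_I\cdot\phi_j|\le C\sqrt N/j$ we get $|h_I|^2\le Cn_0/j_0$. Also
  $\max|h_I(i)|=O(N^{-1/2})$. By \eqref{static} we can fix $j_0=j_0(T)$ so
  that the last sum exceeds $e^{-8\kappa T}K$ with $\pi_N$-probability at
  most $e^{-3K}$. By \eqref{hit}, this does not happen before time $TN^2$,
  outside $\Prob_\mu$-probability $e^{-K}$.

  Next apply \eqref{static} on a $\frac12$-net of the unit sphere in the span
  of $\phi_1,\dots,\phi_{j_0}$. It gives
  $\mu(\sum_{j\le j_0}Y_j^2>CK)\le e^{-K}$, with $C$ independent of $j_0$.
  Use Proposition~\ref{prop_modes} for $j\le j_0$ with
  $\delta^2=e^{-8\kappa T}/j_0$. Outside probability $C'N^{-\eps}$, the
  process then stays in $\{Q_{n_0}\le Cz\}$ throughout the time interval
  $[(T-1)N^2,TN^2]$.

  For $t$ in this interval, let $g_t$ be the density of $\X(t)$ restricted to
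  paths that have stayed in that set since time $(T-1)N^2$. Then
  \[
    1-C'N^{-\eps}\le\|g_t\|_1\le1\;,\qquad
    \tfrac14\le\|g_t\|^2\le e^K,\qquad
    \tfrac d{dt}\|g_t\|^2=-2\cD(g_t)\;.
  \]
  So at some time $N^2\cD(g_t)\le K\|g_t\|^2$. At that time
  Proposition~\ref{prop_nash} gives $\|g_t\|^2\le e^{Cz}$, because
  $K/n_0\le z$ and $\sqrt K+n_0=o(z)$. The bound persists until time $TN^2$.
  Discard the set $\{g_{TN^2}>e^{2Cz}\}$, which carries mass at most
  $e^{-Cz}$, and normalize.
\end{proof}

\begin{theorem}[Cutoff for a given initial entropy]\label{thm_general}
  Assume {\rm(A1)} and {\rm(A2)}. Let $0<\beta\le1$, and let $t_N$ be given
  by \eqref{tN} and \eqref{GK}.
  \begin{enumerate}
  \item If $\theta>\beta$, then $\TV{\mu_{\theta t_N}-\pi_N}\to0$ for every
    sequence of initial laws with $H(\mu|\pi_N)=o(N^\beta\log N)$.
  \item If $0\le\theta<\beta$, then $\TV{\mu_{\theta t_N}-\pi_N}\to1$ for some
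    sequence of initial laws $\mu\in\cM(N^\beta)$.
  \end{enumerate}
\end{theorem}
\begin{proof}
  Fix a small $\eps>0$. The dynamics does not increase distances, so errors
  made at successive stages simply add up.

  (1) Since $\E[f_0\log_+f_0]\le H(\mu|\pi_N)+1$, the law $\mu$ is within
  $o(1)$ of $\cM(\eps N^\beta\log N)$. For a law in this class,
  Corollary~\ref{cor_crude} gives $\cR\le\frac13N^{\beta-\eps}$ after time
  $C\eps N^2\log N$. Truncating the density, we are then within $o(1)$ of
  $\cM(N^{\beta-\eps})$.

  By \eqref{static}, Proposition~\ref{prop_step} applies with $b=C\sqrt K$.
  It replaces $K$ by $Ce^{-2\kappa T}K$, which is at most
  $e^{-2\kappa T/(1+\eps)}K$ for a large fixed $T$. We iterate until
  $K\le N^\eps$. This takes time at most $(1+\eps)\beta t_N+TN^2$, and the
  total error is $O(N^{-\eps}\log N)$. After a further time
  $C\eps N^2\log N$, Corollary~\ref{cor_crude} gives $\cR\le N^{-\eps}$, so
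  the distance to $\pi_N$ is $o(1)$. For small $\eps$ the total time is less
  than $\theta t_N$.

  (2) Let $\mathcal C(b)$ be the set of $\mu\in\cM(C_3b^2)$ that are
  supported on $\{b\le Y_1\le2b\}$. Put $b_0=N^{\beta/2-\eps}$. We first show
  that $\mathcal C(b_0)$ is non-empty for a suitable constant
  $C_3\ge\max(1,21C_2)$. Let $y_i$ be independent Gamma variables of shape
  $\gamma$ and mean $1+\frac32b_0\phi_1(i)$. Their law has entropy at most
  $Cb_0^2$ relative to $\nu$, and $Y_1(y/\bar y)\in[b_0,2b_0]$ with
  probability tending to one. The entropy inequality gives
  $\pi_N(b_0\le Y_1\le2b_0)\ge e^{-Cb_0^2}$. We take for $\mu$ the measure
  $\pi_N$ conditioned on this event.

  Fix $T$ with $C_3\le e^{6\kappa T}$ and $2\le e^{\eps\kappa T}$. Start from
  any law in $\mathcal C(b)$, where $N^\eps\le b\le b_0$. By
  Proposition~\ref{prop_step}, the law at time $TN^2$ is within $C'N^{-\eps}$
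  of some $\mu'\in\cM(5C_2e^{-2\kappa T}b^2)$. By
  Proposition~\ref{prop_modes}, up to $\mu'$-mass $C'N^{-\eps}$, the value of
  $Y_1$ lies in one of the three intervals $[b',2b')$ with
  $b'e^{\kappa T}/b\in\{\frac12,1,2\}$. Discard those of mass less than
  $1/N$, and condition $\mu'$ on each of the others. The conditioned law lies
  in $\cM(20C_2b'^2+\log N)$, hence in $\mathcal C(b')$.

  So, up to an error $C'N^{-\eps}$, one step produces a mixture of laws in
  classes $\mathcal C(b')$ with $e^{-(1+\eps)\kappa T}b\le b'\le b$. During
  $\lceil\theta t_N/(TN^2)\rceil$ steps every value of $b$ that occurs is at
  least $c_TN^{\beta/2-\eps-(1+\eps)\theta/2}$, which exceeds $N^\eps$ for
  small $\eps$. At the end, $Y_1\ge N^\eps$ with probability $1-o(1)$. Under
  $\pi_N$ this event has probability $o(1)$, by \eqref{static}. The claim
  follows because the distance to $\pi_N$ is non-increasing in time.
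\end{proof}

\section{Arbitrary initial configurations}
\label{sec_worst}

We now assume that the pair $(a,b)$ jumps to $(t,a+b-t)$ at rate
$w(a,b;t)\,dt$, where $w=0$ for $t\notin(0,a+b)$, and that the following
hold.
\begin{itemize}
\item[(B1)] For all $\lambda>0$,
  $w(\lambda a,\lambda b;\lambda t)=\lambda^{m-1}w(a,b;t)$. Moreover
  $w(a,b;t)=w(b,a;a+b-t)$.
\item[(B2)] For each $z>0$, the rate $\int_0^zw(a,b;t)\,dt$ is non-increasing
  in $a$ and $b$ on $\{a\ge z\}$. The rate $\int_z^\infty w(a,b;t)\,dt$ is
  non-decreasing in $a$ and $b$ on $\{a\le z\}$.
\item[(B3)] If $a,b,\tilde a,\tilde b\in[1/R,R]$ and
  $|a-\tilde a|,|b-\tilde b|,|h|\le\delta\le1$, then
  $\int|w(a,b;t)-w(\tilde a,\tilde b;t+h)|\,dt\le CR^C\delta^c$.
\end{itemize}
Condition (B2) is a continuous analogue of the attractiveness conditions of
\cite{GS}.

\begin{lemma}[Monotone coupling]\label{lem_mono}
  If $x\le\tilde x$ coordinatewise in $(0,\infty)^N$, then the processes
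  started from $x$ and $\tilde x$ can be coupled so that they stay ordered.
\end{lemma}
\begin{proof}
  Give each edge a common clock of constant rate, so large that at a ring
  each process stays put with probability at least $\frac12$. Let
  $(a,b)\le(\tilde a,\tilde b)$ be the two pairs before a ring, and let
  $a',\tilde a'$ be the left energies after it. We have
  $\Prob(a'<z)\ge\Prob(\tilde a'<z)$ for all $z$. For $z\le a$ and for
  $z>\tilde a$ this is (B2). For the remaining $z$ the two sides are
  separated by $\frac12$. By symmetry the right energies are stochastically
  ordered too. The quantile coupling of the left energies is also the
  quantile coupling of the right ones, so it orders both.
\end{proof}

Fix $x\in\cS_N$ and let $y$ be uniform on $\{y\in\cS_N:\min y_i\ge\frac12\}$.
For $0\le\delta\le\frac12$ let $\X^\delta$ be the process on $\cS_N$ started
from $(x+\delta y)/(1+\delta)$. By (B1),
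$(1+\delta)\X^\delta((1+\delta)^mt)$ is the process started from
$x+\delta y$. The $\ell^1$ distance of two ordered processes is conserved. So
for $\delta\le\delta'$ and $t\ge0$ there are $t'\ge t$ and a coupling with
\begin{equation}\label{compare}
  |\X^\delta(t)-\X^{\delta'}(t')|_1\le2\delta'N\;.
\end{equation}

For $\delta>0$ the law of $\X^\delta(0)$ is uniform on a simplex of relative
volume at least $(\delta/4)^N$, on which $(\delta/4)^N\le\prod x_i\le1$. The
density of $\pi_N$ relative to the uniform law on $\cS_N$ is at least
$c^N\prod x_i^{\gamma-1}$. Hence
\begin{equation}\label{initial}
  \text{the law of }\X^\delta(0)\text{ lies in }\cM(CN\log(1/\delta))\;.
\end{equation}
We will need $\delta=N^{-A}$ with $A$ large, and then \eqref{initial} is just
too weak for Theorem~\ref{thm_general}. The next lemma removes the logarithm.

\begin{lemma}[Warming up]\label{lem_warm}
  Fix $A\ge1$ and $\eps\in(0,1)$, and let $\delta=N^{-A}$. At some time
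  $t\le C\eps N^2\log N$ the law of $\X^\delta(t)$ is within $o(1)$ of
  $\cM(CN)$, uniformly in $x$.
\end{lemma}
\begin{proof}
  Group the cells into intervals $J$ of length between $L$ and $3L$, where
  $L=N^{1-\eps/2}$. By \eqref{static},
  $\pi_N(|\rho_J-1|>\frac18)\le2e^{-cL}$. Let $\delta'=N^{-\eps}$. By
  \eqref{initial} and Corollary~\ref{cor_crude}, the process $\X^{\delta'}$
  has $\cR\le N^{1-\eps}=o(L)$ at all times after $t_1=C\eps N^2\log N$. By
  the Cauchy--Schwarz inequality, at each such time it satisfies
  $\max_J|\rho_J-1|\le\frac18$ with probability $1-o(1)$. By \eqref{compare},
  for each $t\ge t_1$ the state $\X^\delta(t)$ satisfies
  $\max_J|\rho_J-1|\le\frac14$ with probability $1-o(1)$.

  By \eqref{production} and \eqref{initial}, there is $t\in[t_1,t_1+N^2]$ at
  which the density $f$ of $\X^\delta(t)$ has
  $\cD(\sqrt f)\le CAN^{-1}\log N$. Summing \eqref{flat} with $\eta=\frac14$
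  over the intervals $J$ gives
  \[
    \E[f;\Omega^c]\le o(1)+CL\,\cD(\sqrt f)=o(1)\;.
  \]
  Let $g=(\sqrt f-e^{MN})_+$, so that $\cD(g)\le\cD(\sqrt f)$ and
  $\|g\|_1\le e^{-MN}$. Apply Lemma~\ref{lem_stagger} with $n\sim N^{2/3}$
  and $z=N$, noting that $Q_n\le N$ on $\Omega$. For a large constant $M$ we
  get $\|g\|\to0$. Finally $\E[f;f>4e^{2MN}]\le4\|g\|^2$.
\end{proof}

The last step makes two very close configurations coalesce, in the spirit of
\cite{RW,CLL20}. It uses the partial sum coordinates of \cite{GKS}.

\begin{lemma}[Coalescence]\label{lem_coal}
  There is $A\ge1$ with the following property. Suppose $\X(0)\sim\mu$ can be
  coupled with $\mathsf Z(0)\sim\pi_N$ so that
  $|\X(0)-\mathsf Z(0)|_1\le2N^{1-A}$ with probability $1-o(1)$. Then
  $\TV{\mu_{N^2}-\pi_N}\to0$.
\end{lemma}
\begin{proof}
  We first prove two facts about the stationary process $\mathsf Z$ on
  $[0,N^2]$. For large $k$ we have $\pi_k(x_1<z)\le Cz^\gamma$. So by
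  \eqref{hit} all energies stay above $N^{-5/\gamma}$ with probability
  $1-o(1)$.

  Second, every edge jumps with probability $1-o(1)$. Put
  $\Lambda_i=\Lambda(x_i,x_{i+1})$. The process killed at the first jump of
  edge $i$ has the quadratic form
  \[
    \sum_{j\ne i}\cD_j(g)+\E[\Lambda_ig^2]
    \ge\tfrac13\big(\cD(g)+\E[\Lambda_ig^2]\big)\;.
  \]
  For a small constant $z$, \eqref{local} gives
  $\E[g^2;\Omega,x_i<z]\le\frac12\|g\|^2+C\ell^2\cD(g)$. On $\{x_i\ge z\}$ we
  have $\Lambda_i\ge c$, and $\Omega^c$ is controlled by \eqref{flat}. So the
  form is at least $c\|g\|^2/N$, and edge $i$ fails to jump with probability
  at most $e^{-cN}$.

  In the coordinates $u_i=x_1+\dots+x_i$, edge $i$ changes only $u_i$, and
  moves it to $u$ at rate $w(x_i,x_{i+1};u-u_{i-1})\,du$. Let $\X$ and
  $\mathsf Z$ jump to the same $u$ at the minimum of their two rates. Call
  any other jump a failure. Before the first failure the coordinates of the
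  two processes differ by at most $2N^{1-A}$, and they agree on every edge
  that has jumped. By (B3) and the first fact, the total rate of failures is
  at most $N^{-3}$ if $A$ is large. So $\X(N^2)=\mathsf Z(N^2)$ with
  probability $1-o(1)$.
\end{proof}

\begin{theorem}[Worst-case cutoff]\label{thm_worst}
  Assume {\rm(A1)}, {\rm(A2)} and {\rm(B1)--(B3)}. Then
  \[
    \lim_{N\to\infty}\ \sup_{x\in\cS_N}
    \TV{\Prob_x(\X(\theta t_N)\in\cdot\,)-\pi_N}
    =\begin{cases}1&\text{if }\theta<1\;,\\0&\text{if }\theta>1\;.\end{cases}
  \]
\end{theorem}
\begin{proof}
  The case $\theta<1$ follows from Theorem~\ref{thm_general}(2) and
  convexity. Let $1<\theta'<\theta$ and take any sequence of initial states.
  Let $\delta'=N^{-A}$, with $A$ from Lemma~\ref{lem_coal}. Apply
  Lemma~\ref{lem_warm} with small $\eps$, and then
  Theorem~\ref{thm_general}(1) with $\beta=1$. This shows that the law of
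  $\X^{\delta'}(t)$ is within $o(1)$ of $\pi_N$ for all $t\ge\theta't_N$. By
  \eqref{compare} with $\delta=0$, the law of $\X(\theta't_N)$ satisfies the
  hypothesis of Lemma~\ref{lem_coal}. It remains to note that $N^2=o(t_N)$.
\end{proof}

\begin{remark}
  The constant rate kernel $q=\B$ satisfies all five conditions with $m=0$,
  and has $D=\frac12$. Then $t_N=\pi^{-2}N^2\log N$, in agreement with
  \cite{CLL20}, where $\gamma\ge1$.
\end{remark}

\section{Example: the billiard chain}
\label{sec_example}

Let $d\ge2$ be the dimension of the balls. Let $\chi$ be the square of one
coordinate of a uniform unit vector in $\mathbb R^d$, so that $\chi$ has law
Beta$(\frac12,\frac{d-1}2)$. With $k=\frac{d-3}2$ and a constant $c_d>0$, put
\begin{equation}\label{kernel}
  w(a,b;t)=c_d\,a^{1-d/2}\;\E\big[(t-b\chi)^k;\ b\chi<t\big]
  \qquad\text{for }0<t<a\;.
\end{equation}
Extend $w$ to $a<t<a+b$ by $w(a,b;t)=w(b,a;a+b-t)$. For $d=3$ and $d=2$ the
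right side of \eqref{kernel} is a constant multiple of
\[
  \sqrt{\frac{t\wedge b}{ab}}\qquad\text{and}\qquad
  \int_0^{\pi/2}\frac{d\varphi}{\sqrt{(t\vee b)-(t\wedge b)\sin^2\varphi}}\;,
\]
respectively. These are the kernels of \cite{GG09} and \cite{GG08}, as
displayed in \cite[Section 1]{S16}. The first is the kernel of
\cite[Section 5]{GKS}, with its original square root rate.

\begin{lemma}[Verification of the assumptions]\label{lem_verify}
  The kernel \eqref{kernel} satisfies {\rm(A1)}, {\rm(A2)} and
  {\rm(B1)--(B3)} with $\gamma=d/2$ and $m=1/2$.
\end{lemma}
\begin{proof}
  Condition (B1) is immediate. For $t<a$,
  \[
    (ab)^{d/2-1}\,w(a,b;t)=c\int_0^{t\wedge b}(t-z)^k(b-z)^kz^{-1/2}\,dz\;.
  \]
  The reverse jump lowers the right energy to $b$ next to a site of energy
  $t$. It gives the same expression with $t$ and $b$ exchanged. This proves
  (A1).

  Integrating \eqref{kernel} gives, for $z\le a$ and for $z\ge a$
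  respectively,
  \begin{align*}
    \int_0^zw(a,b;t)\,dt&=c\,a^{1-d/2}\;\E\big[(z-b\chi)_+^{(d-1)/2}\big]\;,\\
    \int_z^\infty w(a,b;t)\,dt&=c\,\sqrt b\;
    \E\Big[\Big(1-\frac{z-a(1-\chi)}b\Big)_+^{(d-1)/2}\Big]\;.
  \end{align*}
  Since $d\ge2$ and $0\le\chi\le1$, (B2) follows. Taking $z=a$ shows
  $\Lambda(a,b)\le C\sqrt{a+b}$.

  For the lower bound in (A2) we may assume $a+b=1$ and $t<a$. Restricting
  \eqref{kernel} to $\chi\le t/2$ gives
  $w\ge c\,t^{k+1/2}\ge c\,[t(1-t)]^{d/2-1}$.

  Finally, $w$ is an average over $\chi$ of
  $c_d\,a^{1-d/2}(t-b\chi)^k\one\{b\chi<t<a\}$ and its mirror image. Since
  $k\ge-\frac12$, changing the parameters or translating $t$ by at most
  $\delta$ changes each of these functions by at most $CR^C\sqrt\delta$ in
  $L^1(dt)$. This is (B3).
\end{proof}

Multiplying all energies by $\bar e$ speeds up the process by the factor
$\sqrt{\bar e}$. Theorem~\ref{thm_worst} and Lemma~\ref{lem_verify} therefore
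prove the following.

\begin{theorem}[Mixing time of the billiard chain]\label{thm_billiard}
  Let $d\ge2$, and let $D_d\in(0,\infty)$ be the coefficient \eqref{GK} of
  the kernel \eqref{kernel}. Consider the billiard chain with $N$ sites and
  mean energy $\bar e>0$. Let $t_{\mathrm{mix}}(\eta)$ be the first time at
  which its total variation distance to equilibrium is at most $\eta$ from
  every initial configuration. Then for every $\eta\in(0,1)$
  \[
    \lim_{N\to\infty}\frac{t_{\mathrm{mix}}(\eta)}{N^2\log N}
    =\frac1{2\pi^2D_d\sqrt{\bar e}}\;.
  \]
\end{theorem}

\begin{remark}
  For $d=2,3$ the infimum in \eqref{GK} is strictly smaller than its value at
  $F=0$, by \cite[Theorem 1]{S16}. The cutoff thus occurs strictly later than
  the static part of the conductivity would predict.
\end{remark}

\section{Conclusion}

We have determined the mixing time of the billiard chain to leading order,
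from the worst initial configuration and with the mechanical rates. The only
trace of the collision rule in the answer is the Green--Kubo coefficient.
Theorem~\ref{thm_general} shows that the same holds for all kernels
satisfying (A1) and (A2), for initial laws of entropy $o(N\log N)$. This
includes the billiard rates with a lower cut-off, as proposed in \cite{GKS}.

Monotonicity entered only to reduce an arbitrary configuration to such a law.
We expect that (B2) can be dropped, but we have not proved this. We have also
not determined the width of the cutoff window. It should be of order $N^2$,
and a proof along these lines would need a rate of convergence in
Proposition~\ref{prop_dec}. Finally, Section~\ref{sec_ineq} uses the
one-dimensional geometry, and lattices of higher dimension require a
different argument.

\begin{thebibliography}{99}

\bibitem{CLL20} P. Caputo, C. Labb\'e, H. Lacoin, \emph{Mixing time of the
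adjacent walk on the simplex}, Ann. Probab. 48 (2020).

\bibitem{CLL22} P. Caputo, C. Labb\'e, H. Lacoin, \emph{Spectral gap and
cutoff phenomenon for the Gibbs sampler of $\nabla\varphi$ interfaces with
convex potential}, arXiv:2007.10108.

\bibitem{C} J. P. Chen, \emph{Canonical local equilibrium and cutoff profiles
for the symmetric exclusion process on discrete tori}, arXiv:2609.10304.

\bibitem{GQ} F. Gao, J. Quastel, \emph{Moderate deviations from the
hydrodynamic limit of the symmetric exclusion process}, Sci. China Ser. A 46
(2003).

\bibitem{GG08} P. Gaspard, T. Gilbert, \emph{On the derivation of Fourier's
law in stochastic energy exchange systems}, J. Stat. Mech. (2008), P11021.

\bibitem{GG09} P. Gaspard, T. Gilbert, \emph{Heat transport in stochastic
energy exchange models of locally confined hard spheres}, J. Stat. Mech.
(2009), P08020.

\bibitem{GS} T. Gobron, E. Saada, \emph{Couplings, attractiveness and
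hydrodynamics for conservative particle systems}, Ann. Inst. H. Poincar\'e
Probab. Stat. 46 (2010).

\bibitem{GMT} S. Goel, R. Montenegro, P. Tetali, \emph{Mixing time bounds via
the spectral profile}, Electron. J. Probab. 11 (2006).

\bibitem{GKS} A. Grigo, K. Khanin, D. Sz\'asz, \emph{Mixing rates of particle
systems with energy exchange}, Nonlinearity 25 (2012), 2349--2376.

\bibitem{HKS} J. Hermon, G. Kozma, J. Salez, \emph{Universality of cutoff for
the exclusion process}, arXiv:2609.31187.

\bibitem{H} F. Hern\'andez, \emph{Equilibrium fluctuations for a nongradient
energy conserving stochastic model}, arXiv:1006.5861.

\bibitem{KQS} S. Kim, M. Quattropani, F. Sau, \emph{Spectral gap of the KMP
and other stochastic exchange models on arbitrary graphs}, arXiv:2505.02400.

\bibitem{KL} C. Kipnis, C. Landim, \emph{Scaling limits of interacting
particle systems}, Springer, 1999.

\bibitem{L} H. Lacoin, \emph{Mixing time and cutoff for the adjacent
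transposition shuffle and the simple exclusion}, Ann. Probab. 44 (2016),
1426--1487.

\bibitem{RW} D. Randall, P. Winkler, \emph{Mixing points on an interval},
Proceedings of ANALCO, 2005.

\bibitem{S15} M. Sasada, \emph{Spectral gap for stochastic energy exchange
model with nonuniformly positive rate function}, Ann. Probab. 43 (2015),
1663--1711.

\bibitem{S16} M. Sasada, \emph{Thermal conductivity for stochastic energy
exchange models}, arXiv:1611.08866.

\bibitem{Sh} A. Shapira, \emph{A Thomson-type variational principle for
diffusion coefficients}, arXiv:2606.04636.

\bibitem{TY} P. Tang, S. Yang, \emph{Cutoff of the interchange process with
inhomogeneous conductances}, arXiv:2611.36779.

\bibitem{V} S. R. S. Varadhan, \emph{Nonlinear diffusion limit for a system
with nearest neighbor interactions II}, in: Asymptotic problems in
probability theory, Pitman Res. Notes Math. 283, 1993.

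\bibitem{Wa} F.-Y. Wang, \emph{Functional inequalities for empty essential
spectrum}, J. Funct. Anal. 170 (2000).

\bibitem{Wi} D. B. Wilson, \emph{Mixing times of lozenge tiling and card
shuffling Markov chains}, Ann. Appl. Probab. 14 (2004).

\end{thebibliography}

\end{document}
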